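\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{restated}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\jj}{\mathfrak{j}}

\title{Higher property (T), lattices and finiteness conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
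Kazhdan's property (T) passes from a locally compact group to its lattices, and it forces a discrete group to be finitely generated. We show that the higher-degree analogs of both statements fail. We construct a locally compact group whose unitary cohomology vanishes in degrees 1 and 2 and which contains a lattice without property $(\T_2)$. In particular, higher property (T) is not an invariant of measure equivalence. For every $n$ we also find a linear group with property $(\T_n)$ that is not of type $\FP_2(\QQ)$, which answers a question of Kazhdan. Both results rest on a vanishing theorem for groups of elementary matrices, which also gives higher property (T) for universal lattices.
\end{abstract}

Property (T) can be expressed as the vanishing of cohomology in degree 1, and so it has natural analogs in higher degrees. Bader and Nowak \cite{BN} pointed to such analogs as a source of groups to which their deformation theorem applies, and the subject has since been connected with stability, expansion and rigidity, see \cite{BS2}. We follow the terminology of Bader and Sauer \cite{BS1}, which differs from that of \cite{BN}. A locally compact group $G$ has \emph{property $[\T_n]$} if
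$$H^k(G,V)=0\qquad\text{for } 1\le k\le n$$
for every unitary representation $V$. It has \emph{property $(\T_n)$} if this holds whenever $V$ has no non-zero invariant vectors. For $n=1$ both conditions are equivalent to property (T).

Kazhdan \cite{Kaz} introduced property (T) for the sake of two facts: it is inherited by lattices, and a discrete group with property (T) is finitely generated. The theme of this paper is whether these facts survive in higher degrees. Properties $[\T_n]$ and $(\T_n)$ do pass to cocompact lattices, but for general lattices the question has remained open, see the introduction of \cite{Mar}. Our main result answers it in the negative.

\begin{theorem}\label{thm:main}
There exist a second countable, totally disconnected, locally compact group $G$ and lattices $\Gamma_0,\Gamma_1\subseteq G$ such that
\begin{enumerate}
\item $G$ and $\Gamma_1$ have property $[\T_2]$,
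\item $H^2(\Gamma_0,\CC)\neq0$, and $H^2(\Gamma_0,V)\neq 0$ for some unitary representation $V$ without non-zero invariant vectors.
\end{enumerate}
\end{theorem}

Lattices in a common group are measure equivalent. Property (T) is an invariant of measure equivalence \cite{Fur}, and so is the vanishing of each $\ell_2$-Betti number \cite{Gab}. In contrast we obtain the following.

\begin{corollary}
Neither $[\T_2]$ nor $(\T_2)$ is inherited by lattices, and neither is an invariant of measure equivalence.
\end{corollary}

Finite generation is the condition $\FP_1(\QQ)$, and Kazhdan asked whether $(\T_n)$ implies $\FP_n(\QQ)$ \cite[Question 15]{BS2}. Groups with $[\T_2]$ need not be finitely presented, but the examples given in \cite{BS2} are of type $\FP_\infty(\QQ)$. The next theorem shows that the answer is negative for every $n\ge2$. Here $\E_m(R)$ is the group generated by the elementary $m\times m$ matrices over a ring $R$, and $\St_m(R)$ is the Steinberg group.

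\begin{theorem}\label{thm:fp}
Let $R=\ZZ\langle x,y\rangle/(yx^ky: k\ge0)$ and let $n\ge2$. For all sufficiently large $m$,
\begin{enumerate}
\item $\E_m(R)$ is a linear group with property $(\T_n)$ which is not of type $\FP_2(\QQ)$,
\item $\St_m(R)$ has property $[\T_2]$ and is not of type $\FP_2(\QQ)$.
\end{enumerate}
\end{theorem}

Both theorems depend on the following vanishing result.

\begin{theorem}\label{thm:rings}
Let $R$ be a finitely generated associative ring with unit.
\begin{enumerate}
\item $\St_m(R)$ has property $[\T_2]$ for all sufficiently large $m$.
\item If $R$ has finite stable rank then, for every $n$, the group $\E_m(R)$ has property $(\T_n)$ for all sufficiently large $m$.
\end{enumerate}
\end{theorem}

Part (2) applies to all finitely generated commutative rings, and in particular to the universal lattices $\SL_m(\ZZ[x_1,\dots,x_k])$. Property (T) for the universal lattices is due to Shalom \cite{Sh2} and Vaserstein, and for arbitrary finitely generated rings to Ershov and Jaikin-Zapirain \cite{EJ}, whose estimate of the Kazhdan constant we use throughout. For $R=\ZZ$ Bader and Sauer \cite{BS1} proved $(\T_{m-2})$, a much better range than ours, by using the ambient Lie group. No such ambient group is available for a general ring.

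Theorem \ref{thm:main} can be compared with the positive results for lattices in semisimple groups \cite{BS1} and for twin building lattices \cite{Mar}. These use specific information about the geometry at infinity, in the first case the filling inequalities of \cite{LY}. Our example shows that some information of this kind is necessary. The group $G$ is an extension of $\SL_4(\FF_q((t^{-1})))$ by a discrete group. It is built so that classes in degree 2 come from equivariant eigenfunctions on the building, with an eigenvalue larger than the valency. For $G$ such functions are bounded, hence zero. For a non-uniform lattice they can grow in the cusp.

Several of our tools have well-known origins. Deducing vanishing from almost orthogonal subspaces goes back to Garland \cite{Gar}, Dymara and Januszkiewicz \cite{DJ} and Oppenheim \cite{Opp}. The use of spectral measures on abelian subgroups follows Shalom \cite{Sh1} and Kassabov \cite{Kas}. The spectral sequence in Section \ref{sub:stable} is that of Quillen's homological stability argument.

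\tableofcontents

\section{Groups of elementary matrices}

\subsection{Steinberg groups}
Rings are associative with unit, and subrings contain the unit. We write $[g,h]=ghg^{-1}h^{-1}$. For a finite set $A$ with $|A|\ge3$, the group $\St_A(R)$ has generators $x_{ij}(r)$, where $i\neq j$ are in $A$ and $r\in R$, and relations
\begin{align*}
x_{ij}(r)x_{ij}(s)&=x_{ij}(r+s),\\
[x_{ij}(r),x_{jk}(s)]&=x_{ik}(rs)&& (i\ne k),\\
[x_{ij}(r),x_{kl}(s)]&=1&&(j\ne k,\ i\ne l).
\end{align*}
This group is perfect. It maps onto $\E_A(R)\subseteq\GL_A(R)$, with $x_{ij}(r)$ going to the elementary matrix $e_{ij}(r)$. We put $[m]=\{1,\dots,m\}$ and $\St_m=\St_{[m]}$. The natural maps $\St_A(R)\to\St_B(R)$, for $A\subseteq B$, need not be injective, but we still call the pullback along them \emph{restriction}.

If $r_1,\dots,r_d$ generate $R$, then the elements $x_{ij}(r)$ with $r\in\{1,r_1,\dots,r_d\}$ generate $\St_A(R)$. We call them the \emph{standard generators}. We use four known facts. The first three can be found in \cite[\S5, \S9]{Mil} and the last one is \cite[Theorem 6.2]{EJ}.

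\begin{enumerate}
\item[(S1)] For any total order on $A$, the subgroup generated by the $x_{ij}(r)$ with $i<j$ maps injectively to $\GL_A(R)$.
\item[(S2)] Conjugation by $x_{ij}(1)x_{ji}(-1)x_{ij}(1)$ sends $x_{kl}(r)$ to $x_{\tau k,\tau l}(\pm r)$, where $\tau$ is the transposition of $i$ and $j$.
\item[(S3)] For $m\ge5$ every central extension of $\St_m(R)$ splits.
\item[(S4)] If $R$ has $d$ generators and $m\ge3$, then $\St_m(R)$ has property (T), and its Kazhdan constant for the standard generators is at least $c_d/\sqrt m$, where $c_d>0$ depends only on $d$.
\end{enumerate}

\begin{lemma}\label{lem:central}
If $ab=ba=0$, then $z(a,b)=[x_{12}(a),x_{21}(b)]$ is central in $\St_m(R)$. If also $ab'=b'a=0$, then $z(a,b+b')=z(a,b)z(a,b')$.
\end{lemma}
\begin{proof}
The element $z(a,b)$ maps to the identity matrix. It normalizes the subgroup generated by the $x_{1k}(r)$ and $x_{2k}(r)$ with $k\ge3$, so by (S1) it centralizes this subgroup. The same holds for the $x_{k1}(r)$ and $x_{k2}(r)$, and the two subgroups generate $\St_m(R)$. Additivity follows from $[g,hh']=[g,h]\,h[g,h']h^{-1}$.
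\end{proof}

\subsection{Rings of finite stable rank}\label{sub:sr}
Finitely generated commutative rings have finite stable rank, and the stable rank does not change upon factoring out a nilpotent ideal. Let $Y_m$ be the semi-simplicial set whose $p$-simplices are the sequences $((v_0,\varphi_0),\dots,(v_p,\varphi_p))$, where $v_i\in R^m$ and the $\varphi_i$ are linear functionals with $\varphi_i(v_j)=\delta_{ij}$. If $R$ has finite stable rank and $m$ is large in terms of $R$ and $n$, then the following hold, see \cite{Vas,vdK} and \cite[\S5.3]{RWW}.
\begin{enumerate}
\item[(R1)] $Y_m$ is $n$-connected.
\item[(R2)] For $p\le n+1$ the group $\E_m(R)$ is transitive on $p$-simplices, and the stabilizer of the standard one is $\E_{\{p+2,\dots,m\}}(R)$.
\item[(R3)] The map $H_q(\E_{m-1}(R),\ZZ)\to H_q(\E_m(R),\ZZ)$ is an isomorphism for $q\le n$.
\end{enumerate}

\section{Cohomology}

General references are \cite{Bro,BW}. Locally compact groups are second countable, and their cohomology is continuous cohomology. If $\Gamma\subseteq G$ is a cocompact lattice, then restriction to $\Gamma$ is injective on cohomology with unitary coefficients, and the cohomology of $\Gamma$ is that of $G$ with coefficients in the induced representation. Hence $G$ has $[\T_n]$ if and only if $\Gamma$ does.

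\subsection{Finiteness conditions}\label{sub:fin}
A group $\Gamma$ is of type $\FP_n(\QQ)$ if the trivial $\QQ\Gamma$-module $\QQ$ has a projective resolution that is finitely generated in degrees at most $n$. Suppose that $\Gamma$ is of type $\FP_2(\QQ)$ and that $\Gamma=F/K$ with $F$ finitely generated. Then $K^{ab}\otimes\QQ$ is a finitely generated $\QQ F$-module. For free $F$ this follows from Schanuel's lemma applied to the relation module, and in general $K^{ab}$ is a quotient of a relation module.

\subsection{Operators acting on cohomology}
Let $V$ be a unitary representation of a discrete group $G$. We denote an element of $G$ and the corresponding operator by the same letter. Given a subgroup $Z\subseteq G$, or a group mapping to $G$, we write $P_Z$ for the orthogonal projection onto the space $V^Z$ of fixed vectors.

Let $\iota:L\to G$ be a homomorphism. The algebra of bounded operators commuting with $\iota(L)$ acts on $H^n(L,V)$. A class annihilated by an invertible operator in this algebra is zero. This simple remark lets us use spectral gaps without knowing that cohomology is reduced.

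\begin{lemma}\label{lem:commutant}
Let $c\in H^n(G,V)$.
\begin{enumerate}
\item If $g\in G$ centralizes $\iota(L)$, then $g\,\iota^*c=\iota^*c$.
\item If a subgroup $Z\subseteq G$ with property (T) centralizes $\iota(L)$, then $P_Z\,\iota^*c=\iota^*c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim holds because inner automorphisms act trivially on $H^n(G,V)$. For the second, let $\Delta=\sum(1-s)^*(1-s)$, where $s$ runs over a finite generating set of $Z$. Then $\Delta\,\iota^*c=0$. The operator $\Delta+P_Z$ is invertible by property (T), and $(\Delta+P_Z)(1-P_Z)=\Delta$.
\end{proof}

\section{Geometry of fixed subspaces}

\begin{definition}
Let $P'$ and $P''$ be the orthogonal projections onto two closed subspaces of a Hilbert space, and let $P$ be the projection onto their intersection. The subspaces are \emph{$\varepsilon$-orthogonal} if $\|P'P''-P\|\le\varepsilon$.
\end{definition}

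Equivalently, $|\langle v',v''\rangle|\le\varepsilon$ for all unit vectors $v'$, $v''$ in the two subspaces that are perpendicular to the intersection.

\subsection{Simplices of groups}
The next lemma is a form of the decomposition theorem of \cite{DJ}, see also \cite{Opp}. We include a proof in the spirit of \cite{BN}: the complex is a small perturbation of one that is visibly exact.

Let $I=[d]$ and let $V_1,\dots,V_d$ be closed subspaces of a Hilbert space $V_\emptyset$. Put $V_J=\bigcap_{j\in J}V_j$. Let $C^k$ be the space of alternating maps $c:I^{k+1}\to V_\emptyset$ such that $c(A)\in V_{I\setminus A}$ for every tuple $A$. With the simplicial coboundary $\delta$ these spaces form a complex.

\begin{lemma}\label{lem:exact}
For $d\ge3$ there is $\varepsilon_d>0$ such that if the $V_i$ are pairwise $\varepsilon_d$-orthogonal, then $C^\bullet$ is exact in degrees $1,\dots,d-2$.
\end{lemma}
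\begin{proof}
Let the $V_i$ be pairwise $\varepsilon$-orthogonal with $\varepsilon\le1/2$, and let $P_J$ be the projection onto $V_J$. Implicit constants depend only on $d$. For non-empty $J$ put $D_J(v)=\max_{j\in J}\|v-P_jv\|$. We first show that for small $\varepsilon$,
\begin{equation}\label{eq:gap}
\|v-P_Jv\|\le 2d\,D_J(v).
\end{equation}
Let $i\ne j$ be in $J$ and let $w=v-P_{\{i,j\}}v$. Then $\|P_iP_jw\|\le\|w\|/2$ and $w-P_iP_jw=v-P_iP_jv$, so $\|w\|\le4D_J(v)$. Therefore
$$\|(P_iP_j-P_jP_i)v\|=\|(P_iP_j-P_jP_i)w\|\le8\varepsilon D_J(v).$$
A product of at most $d$ projections $P_j$, $j\in J$, moves $v$ by at most $dD_J(v)$, and so multiplies $D_J(v)$ by $O(1)$. Let $T=\prod_{j\in J}P_j$. Commuting $P_i$ through $T$ until it meets the factor $P_i$ gives $D_J(Tv)=O(\varepsilon)D_J(v)\le D_J(v)/2$. Hence $T^kv$ converges to a vector of $V_J$ within distance $2dD_J(v)$ of $v$, which proves \eqref{eq:gap}.

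Now let $c\in C^k$ be a cocycle, $1\le k\le d-2$. Define
$$Q_i=P_i(1-P_{i-1})\cdots(1-P_1),\qquad Q=(1-P_d)\cdots(1-P_1),$$
so that $\sum_iQ_i=1-Q$. For $A\in I^k$ put $hc(A)=\sum_iQ_i\,c(i,A)$. The map $A\mapsto c(i,A)$ has coboundary $c$, so $\delta hc=c-Qc$. Each value of $c$ is fixed by some $P_j$, because $k+1<d$. Since the projections commute up to $2\varepsilon$, we get $\|Qc\|=O(\varepsilon)\|c\|$.

Let $j\notin A$. Then $(1-P_j)Q_j=0$. For $i\neq j$ the vector $c(i,A)$ is fixed by $P_j$, so $\|(1-P_j)Q_ic(i,A)\|=O(\varepsilon)\|c\|$. By \eqref{eq:gap} the cochain $Hc\in C^{k-1}$ given by $Hc(A)=P_{I\setminus A}hc(A)$ satisfies $\|Hc-hc\|=O(\varepsilon)\|c\|$. Thus $\delta H$ is within $O(\varepsilon)$ of the identity on the space of cocycles, and for small $\varepsilon$ it is surjective.
\end{proof}

Consider locally compact groups $L_J$, for $J\subsetneq I$, with compatible continuous homomorphisms $L_J\to L_{J'}$ for $J\subseteq J'$. Assume that for $J\ne\emptyset$ the group $L_J$ is generated by the images of the groups $L_j=L_{\{j\}}$, $j\in J$. Let $G$ be their direct limit as an abstract group. Assume that $G$ carries a locally compact topology for which the maps $L_J\to G$ are continuous and some open subgroup of $L_\emptyset$ embeds as an open subgroup of $G$.

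\begin{proposition}\label{prop:patch}
Let $d\ge4$ and let $V$ be a unitary representation of $G$. Assume that
\begin{enumerate}
\item $H^1(L_J,V)=0$ for all $J\subsetneq I$,
\item the subspaces $V^{L_i}$ are pairwise $\varepsilon_d$-orthogonal.
\end{enumerate}
Then $H^1(G,V)=0$, and the map $H^2(G,V)\to\bigoplus_{a\in I}H^2(L_{I\setminus a},V)$ is injective.
\end{proposition}
\begin{proof}
We apply Lemma \ref{lem:exact} to the spaces $V_J=V^{L_J}$. A 1-cocycle of $G$ restricts on $L_{I\setminus a}$ to the coboundary of some $v_a\in V$, and the differences $v_b-v_a$ form a cocycle in $C^1$. By exactness we can change each $v_a$ by an element of $V_{I\setminus a}$ so that all $v_a$ coincide. Hence $H^1(G,V)=0$.

Now take a class in the kernel of the map, and let $\widetilde G$ be the corresponding extension of $G$ by $V$. There are continuous lifts $s_a:L_{I\setminus a}\to\widetilde G$. By (1), the lift $s_b$ is the conjugate of $s_a$ by some $v_{ab}\in V$ on $L_{I\setminus\{a,b\}}$, and we take $v_{ba}=-v_{ab}$. The vector $v_{ab}+v_{bc}+v_{ca}$ is fixed by $L_{I\setminus\{a,b,c\}}$, so $\delta v$ is a cocycle in $C^2$. By exactness we can change $v$ by an element of $C^1$ to achieve $\delta v=0$, and this does not affect the defining property of the $v_{ab}$. Then $v_{ab}=v_b-v_a$ for some $v_a\in V$. After conjugating each $s_a$ by $-v_a$ the lifts are compatible. They define a splitting $G\to\widetilde G$, which is continuous because it is continuous on an open subgroup.
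\end{proof}

\subsection{Fixed subspaces of Steinberg groups}
The following two lemmas provide almost orthogonal subspaces. Both estimates are uniform in the representation $V$.

\begin{lemma}\label{lem:corner}
Let $R$ have $d$ generators, let $m\ge4$, and let $V$ be a unitary representation of $\St_m(R)$. The fixed subspaces $V_i$ of the groups $\St_{[m]\setminus i}(R)$ are pairwise $(C_d/\sqrt m)$-orthogonal, where $C_d$ depends only on $d$.
\end{lemma}
\begin{proof}
Any two of these groups generate $\St_m(R)$, so we may assume that $V$ has no non-zero invariant vectors and estimate the projection of a unit vector $v\in V_1$ onto $V_2$. For $i\ge2$ let $v_i$ be the projection of $v$ onto $V_i$. By (S2) all the $v_i$ have the same norm $\alpha$. The generator $x_{kl}(r)$ fixes $v_i$ unless $i\in\{k,l\}$, so it moves $u=\sum_{i\ge2}v_i$ by at most $4\alpha$. By (S4),
$$(m-1)\alpha^2=\langle u,v\rangle\le\|u\|\le4\alpha\sqrt m/c_d.\qedhere$$
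\end{proof}

\begin{lemma}\label{lem:subrings}
Let $R$ be generated by two finitely generated subrings $R'$ and $R''$, and let $\varepsilon>0$. If $m$ is large enough, then in every unitary representation of $\St_m(R)$ the fixed subspaces of $\St_m(R')$ and $\St_m(R'')$ are $\varepsilon$-orthogonal.
\end{lemma}
\begin{proof}
Again we may assume that there are no non-zero invariant vectors. Let $v$ be a unit vector fixed by $\St_m(R')$ and let $k=\lfloor m/2\rfloor-1$. For disjoint $A,B\subseteq[m]$ the elements $x_{ij}(r)$ with $i\in A$, $j\in B$, $r\in R''$ define a representation of the abelian group $(R'')^{A\times B}$. Let $p(A,B)$ be the projection onto its fixed vectors. We claim that if $|B|=k$ and $l\notin A\cup B$, then
\begin{equation}\label{eq:move}
\|p(A,B)v-p(A,B\cup l)v\|^2\le2^{-k}.
\end{equation}
Write a character of $(R'')^{A\times(B\cup l)}$ as $(\chi_j)_{j\in B\cup l}$, where each $\chi_j$ is a character of $(R'')^A$, and let $\mu$ be the spectral measure of $v$. The left side of \eqref{eq:move} is the measure of the set
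$$\Omega=\{\chi:\ \chi_j=0\text{ for all }j\in B,\ \chi_l\ne0\}.$$
For $j\in B$ the element $x_{jl}(1)$ fixes $v$, so $\mu$ is invariant under the substitution $\chi_j\mapsto\chi_j+\chi_l$. Performing these substitutions for the $j$ in an arbitrary subset of $B$ gives $2^k$ pairwise disjoint images of $\Omega$. This proves \eqref{eq:move}. The same argument applies with the roles of rows and columns exchanged.

Consider now pairs $(A,B)$ with $|A|=|B|=k$. Replacing one index of $A$ or $B$ by an unused index changes $p(A,B)v$ by at most $2\cdot2^{-k/2}$. Any two pairs are connected by at most $3m$ such replacements, so all the vectors $p(A,B)v$ lie within $6m2^{-k/2}$ of one of them, say $u$. For $r\in R''$ the element $x_{ij}(r)$ fixes $p(A,B)v$ if $i\in A$ and $j\in B$. For $r\in R'$ it fixes $p(A,B)v$ if $i,j\notin A\cup B$. Therefore $u$ is moved by at most $12m2^{-k/2}$ by each standard generator coming from $R'$ or $R''$. By (S4), $\|u\|=O(m^{3/2}2^{-k/2})$. Finally, $v$ and $u$ have the same projection onto the fixed subspace of $\St_m(R'')$.
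\end{proof}

\section{Cohomology of elementary groups}

In this section $R$ is a finitely generated ring. We will show that restriction to a small block is both zero and injective.

\subsection{Restriction to a small block}
In this subsection $G_A$ stands either for $\St_A(R)$ throughout or for $\E_A(R)$ throughout.

\begin{proposition}\label{prop:zero}
Let $n\ge2$, $k\ge3$ and $m\ge3k+3$. Assume that $G_{k+1}$ has property $(\T_{n-1})$. If $V$ is a unitary representation of $G=G_m$ with $V^G=0$, then the restriction $H^n(G,V)\to H^n(G_k,V)$ is zero.
\end{proposition}
\begin{proof}
Let $L=G_{k+1}$. Choose disjoint blocks $A_1=[k+1]$, $A_2$, $A_3$ in $[m]$ of size $k+1$, and denote the $t$-th index of $A_a$ by $(a,t)$. We get homomorphisms $\iota_a:L\to G$ with commuting images, and their product $\iota:L\to G$. Let $p_a$ be the projection onto the fixed vectors of $\iota_a(L)$, and let $p$ be the corresponding projection for $\iota(L)$. Let $Z_a$ be the image of $G_{[m]\setminus A_a}$. Fix $c\in H^n(G,V)$. We divide the proof into three steps.

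1) \emph{A sum formula.} By Lemma \ref{lem:commutant} the class $(1-p_a)\iota_a^*c$ is represented by a cocycle with values in $V_a=(1-p_a)V^{Z_a}$. On $V_a$ the homomorphisms $\iota$ and $\iota_a$ act in the same way, so this cocycle also defines a class $c_a\in H^n(L,\iota^*V)$. We claim that
\begin{equation}\label{eq:sum}
(1-p)\,\iota^*c=c_1+c_2+c_3.
\end{equation}
As a representation of $L^3$, the space $V$ is the sum of the subspaces
$$V(B)=\prod_{a\in B}(1-p_a)\prod_{a\notin B}p_a\;V,\qquad B\subseteq\{1,2,3\},$$
and $V_a\subseteq V(\{a\})$. Let $a\in B$. The cohomology of the $a$-th factor with coefficients in $V(B)$ vanishes below degree $n$. By the Hochschild--Serre spectral sequence, restriction to this factor is injective on $H^n(L^3,V(B))$.

Pull $c$ back to $L^3$ and subtract the inflations of our three cocycles along the three coordinate projections. For $a\in B$ the $V(B)$-component of the difference restricts to zero on the $a$-th factor, so it vanishes. Hence the difference has coefficients in $V(\emptyset)$. Restricting to the diagonal and applying $1-p$ gives \eqref{eq:sum}, since $1-p$ is zero on $V(\emptyset)$ and is the identity on each $V_a$.

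2) \emph{The class $c_1$ is zero.} For $a\ne b$ put
$$y_{ab}=\prod_{t=1}^{k+1}x_{(a,t),(b,t)}(1)\in G.$$
These elements commute with $\iota(L)$ and satisfy the Steinberg commutator relations. Indeed, each of these identities holds for the corresponding block matrices and takes place in one of the subgroups from (S1). By Lemma \ref{lem:commutant} and \eqref{eq:sum}, each $y_{ab}$ fixes $c_1+c_2+c_3$. Moreover $y_{ab}$ fixes $c_e$, where $e$ is the third index, because $y_{ab}\in Z_e$. Thus
$$u=(y_{13}-1)c_1=-(y_{13}-1)c_3.$$
The elements $y_{23}$ and $y_{12}$ commute with $y_{13}$, and they fix $c_1$ and $c_3$ respectively. Hence both fix $u$, and so does $y_{13}=[y_{12},y_{23}]$. This means that $(y_{13}-1)^2c_1=0$. In the same way $(y_{31}-1)c_1$ is fixed by $y_{32}$ and $y_{21}$, hence by $y_{31}$. Exchanging the indices 2 and 3, we find that $(y_{ab}-1)^2c_1=0$ for all $a\ne b$. Therefore $c_1$ is annihilated by the positive operator
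$$T=(1-P_{Z_1})+\sum_{a\ne b}\big((y_{ab}-1)^2\big)^*(y_{ab}-1)^2,$$
which commutes with $\iota(L)$.

For a unitary operator $y$ and a unit vector $v$ we have $\|(y-1)v\|^2\le\|(y-1)^2v\|$. So if $\langle Tv,v\rangle$ is small, then $v$ is almost invariant under $Z_1$ and under all $y_{ab}$. These generate $G$: for $j\in A_3$ the commutators of $y_{12}$ and $y_{21}$ with elements of $Z_1$ include all $x_{(1,t),j}(r)$ and $x_{j,(1,t)}(r)$. Since $G$ has property (T) and $V^G=0$, the operator $T$ is invertible, and $c_1=0$.

3) \emph{Conclusion.} The space $V_1$ is a direct summand of $\iota^*V$, so step 2 gives $(1-p_1)\iota_1^*c=0$. Hence the restriction $c'$ of $c$ to $G_k$ is fixed by $p_1$. By Lemma \ref{lem:commutant} it is also fixed by $P_Z$, where $Z$ is the image of $G_{[m]\setminus[k]}$. The groups $\iota_1(L)$ and $Z$ generate $G$, so $(1-p_1)+(1-P_Z)$ is invertible by property (T). Thus $c'=0$.
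\end{proof}

\subsection{Steinberg groups}

\begin{proof}[Proof of Theorem \ref{thm:rings}(1)]
We first show that there is $k\ge8$ such that for $l>k$ and every unitary representation $V$ of $\St_l(R)$, the restriction
$$H^2(\St_l(R),V)\to H^2(\St_{l-1}(R),V)$$
is injective. Let $I=[5]$, $D=[l]\setminus I$, and $L_J=\St_{D\cup J}(R)$ for $J\subsetneq I$. Each Steinberg relation involves at most four indices, so $\St_l(R)$ is the direct limit of the $L_J$. All $L_J$ have property (T). By Lemma \ref{lem:corner}, applied to the groups $L_{\{i,j\}}$, the spaces $V^{L_i}$ are pairwise $\varepsilon_5$-orthogonal once $l$ is large. A class that vanishes on $\St_{l-1}(R)$ vanishes on every $L_{I\setminus a}$ by (S2), so it is zero by Proposition \ref{prop:patch}.

Let $m\ge3k+3$ and $G=\St_m(R)$. If $V^G=0$, then restriction from $G$ to $\St_k(R)$ is injective on $H^2$, and it is zero by Proposition \ref{prop:zero}. For trivial representations $H^2(G,V)=0$ by (S3). Degree 1 is covered by (S4).
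\end{proof}

\subsection{Finite stable rank}\label{sub:stable}

\begin{proof}[Proof of Theorem \ref{thm:rings}(2)]
We use induction on $n$, the case $n=1$ being (S4). Assume that $\E_l(R)$ has $(\T_{n-1})$ for all large $l$. As in the previous proof, by Proposition \ref{prop:zero} it suffices to show the following: for all large $l$ and every unitary representation $V$ of $G=\E_l(R)$, the restriction $H^n(G,V)\to H^n(\E_{l-1}(R),V)$ is injective.

Consider the spectral sequence of the action of $G$ on $Y_l$, see \cite[VII.7]{Bro}. By (R1) it computes $H^n(G,V)$ in total degree $n$. By (R2), for $p\le n+1$ we have $E_1^{p,q}=H^q(G_\sigma,V)$, where $G_\sigma$ is the stabilizer of a $p$-simplex $\sigma$. The edge homomorphism to $E_1^{0,n}$ is the restriction in question, up to conjugation. It remains to show that $E_2^{p,n-p}=0$ for $1\le p\le n$.

For $q<n$ the induction hypothesis and (R3) give
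$$H^q(G_\sigma,V)=H^q(G_\sigma,V^{G_\sigma})=\Hom(H_q(G,\ZZ),V^{G_\sigma}),$$
naturally in $\sigma$. So in the relevant range the $q$-th row is $\Hom(H_q(G,\ZZ),C^\bullet)$, where $C^p\cong V^{G_\sigma}$ is the space of $G$-equivariant maps from the $p$-simplices to $V$.

For $1\le p\le n+1$ define $h:C^p\to C^{p-1}$ by
$$hc(\sigma)=P_{G_\sigma}\,c(v,\sigma),$$
where $v$ is a vertex such that $(v,\sigma)$ is a simplex. By (R2) the group $G_\sigma$ is transitive on such $v$, so the choice is irrelevant. For $c\in C^p$, $1\le p\le n$, we compute
$$(\delta hc+h\delta c)(\sigma)=c(\sigma)+\sum_{i=0}^p(-1)^i\big(P_{G_{\partial_i\sigma}}-P_{G_\sigma}\big)\,c(v,\partial_i\sigma).$$
The vector $c(v,\partial_i\sigma)$ is fixed by $G_{(v,\partial_i\sigma)}$. Inside $G_{\partial_i\sigma}\cong\E_{l-p}(R)$, this group and $G_\sigma$ are the subgroups obtained by omitting two different indices. By Lemma \ref{lem:corner}, $\|\delta h+h\delta-1\|\le(p+1)C_d/\sqrt{l-p}$, which is less than 1 for large $l$. Hence $\delta h$ is invertible on the $p$-cocycles, and $\delta$ has a linear right inverse on them. Consequently $\Hom(H_q(G,\ZZ),C^\bullet)$ is exact in degree $p$.
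\end{proof}

\subsection{Kazhdan's question}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
The ring $R$ has a $\ZZ$-basis consisting of the monomials $x^a$ and $x^ayx^b$. It embeds in $M_2(\ZZ[x_1,x_2])\subseteq M_2(\CC)$ by
$$x\mapsto\begin{pmatrix}x_1&0\\0&x_2\end{pmatrix},\qquad y\mapsto\begin{pmatrix}0&1\\0&0\end{pmatrix},$$
so $\E_m(R)$ is linear. The ideal $(y)$ has square zero and $R/(y)=\ZZ[x]$, so $R$ has finite stable rank. The vanishing statements now follow from Theorem \ref{thm:rings}.

Let $\widetilde R$ be the quotient of $\ZZ\langle x,y\rangle$ by all monomials that properly contain some $yx^ky$. The kernel $\jj$ of $\widetilde R\to R$ is free abelian with basis $yx^ky$, $k\ge0$, and it is annihilated on both sides by $x$ and $y$. Let $\Gamma$ be $\E_m(R)$ or $\St_m(R)$, and let $K$ be the kernel of the surjection from the finitely generated group $F=\St_m(\widetilde R)$ onto $\Gamma$. Passing to matrices gives an $F$-equivariant homomorphism
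$$K\to1+M_m(\jj)\cong M_m(\ZZ)\otimes\jj,$$
where $F$ acts only on the first tensor factor. Every finitely generated submodule of the target has finite rank. The image of $K$ has infinite rank, since $x_{12}(\jj)\subseteq K$. Thus $K^{ab}\otimes\QQ$ is not finitely generated, and by Section \ref{sub:fin} the group $\Gamma$ is not of type $\FP_2(\QQ)$.
\end{proof}

\section{Cohomology of lattices}

Let $q$ be a prime power, let $S=\SL_4(\FF_q((t^{-1})))$, and let $X$ be the Bruhat--Tits building of $S$, see \cite{AB}. It is a contractible 3-dimensional simplicial complex, and a chamber is a strict fundamental domain for $S$. For a simplex $\sigma$ let $K_\sigma$ be its stabilizer, and let $U_\sigma$ be the intersection of the groups $K_c$ over all chambers $c\supseteq\sigma$. These groups are compact and open. If $\sigma\subseteq\tau$, then $U_\sigma\subseteq U_\tau\subseteq K_\tau\subseteq K_\sigma$.

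The group $\Lambda_0=\SL_4(\FF_q[t])$ is a non-amenable, non-uniform lattice in $S$. There is also a cocompact lattice $\Lambda_1\subseteq S$ \cite{BH}. It is finitely generated and linear, hence residually finite, and it has finitely many conjugacy classes of finite subgroups. Passing to a subgroup of finite index we assume that $\Lambda_1$ is torsion-free.

\subsection{Eigenfunctions on the building}
All vertices of $X$ have the same number of neighbors, which we denote by $\lambda-1$. We will consider vector-valued solutions of the equation
\begin{equation}\label{eq:hecke}
\lambda f(x)=\sum_{y\sim x}f(y),\qquad x\in X^{(0)}.
\end{equation}
Let $W$ be the abelian group with generators $w_x$, $x\in X^{(0)}$, and relations $\lambda w_x=\sum_{y\sim x}w_y$. The group $S$ acts on $W$ with open stabilizers, and $W$ is a finitely generated $\ZZ\Lambda_1$-module. Solutions of \eqref{eq:hecke} are the same as homomorphisms defined on $W$.

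\begin{lemma}\label{lem:eigen}
\begin{enumerate}
\item Every bounded solution of \eqref{eq:hecke} with values in a Hilbert space is zero.
\item There is a non-zero $\Lambda_0$-invariant solution with values in $\CC$. There is also a non-zero $\Lambda_0$-equivariant solution with values in a unitary representation of $\Lambda_0$ without non-zero invariant vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from $\lambda\sup\|f\|\le(\lambda-1)\sup\|f\|$.

For the second, let $n_j(x,y)$ be the number of edge paths of length $j$ from $x$ to $y$, and let $g(x,y)=\sum_{j\ge0}\lambda^{-j-1}n_j(x,y)$ be the Green function. It is positive and $S$-invariant, and it satisfies
$$\sum_yg(x,y)=1,\qquad\lambda g(x,y)-\sum_{x'\sim x}g(x',y)=\delta_{xy}.$$
In particular $g(x',y)\le\lambda g(x,y)$ for $x'\sim x$. Fix a vertex $o$. Since $\Lambda_0$ is not cocompact, there are vertices $y_i$ with $d(o,\Lambda_0y_i)\to\infty$. Define
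$$F_i:X^{(0)}\to\ell_2(\Lambda_0),\qquad F_i(x)(\gamma)=g(x,\gamma y_i).$$
The values are summable because the stabilizer of $y_i$ in $\Lambda_0$ is finite. The maps $f_i=F_i/\|F_i(o)\|$ are equivariant, and $\|f_i(x)\|\le\lambda^{d(o,x)}$. At any given vertex they satisfy \eqref{eq:hecke} for large $i$. Their ultralimit is an equivariant solution $f$ with $\|f(o)\|=1$ and with values in an ultrapower of $\ell_2(\Lambda_0)$. This ultrapower has no non-zero invariant vectors, as $\Lambda_0$ is not amenable. Using $\sum_\gamma g(x,\gamma y_i)$ in place of $F_i(x)$ gives a scalar solution.
\end{proof}

\subsection{An induced ring}
Let $\widetilde Q$ be the ring of matrices
$$\begin{pmatrix}n&b&w'\\0&b'&w\\0&0&n\end{pmatrix},\qquad n\in\ZZ,\quad b,b'\in\ZZ\Lambda_1,\quad w,w'\in W.$$
An element $\gamma\in\Lambda_1$ acts on $\widetilde Q$ by the automorphism which fixes $n$, conjugates $b$ and $b'$ by $\gamma$, and multiplies $w$ and $w'$ by $\gamma$. Denote the matrix units by $E_{ij}$. The corner $WE_{13}$ is an invariant ideal of square zero, on which the above matrix acts from either side as multiplication by $n$. The quotient $Q=\widetilde Q/WE_{13}$ is a finitely generated ring. It is generated by $E_{12}$ and $E_{22}$, finitely many elements $\gamma E_{22}$, and finitely many elements $w_xE_{23}$.

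Let $R$ be the ring of locally constant functions $r:S\to Q$ such that $r(s\gamma)=\gamma^{-1}\cdot r(s)$ for $\gamma\in\Lambda_1$. The group $S$ acts on $R$ by left translations. Define $\widetilde R$ in the same way using $\widetilde Q$. Then $R=\widetilde R/\jj$, where $\jj$ consists of the functions with values in $WE_{13}$. For $w\in W$ the formulas
$$a(s)=E_{12},\qquad\hat w(s)=(s^{-1}w)E_{23},\qquad\check w(s)=(s^{-1}w)E_{13}$$
define elements of $\widetilde R$. The element $a$ is fixed by $S$, and the maps $w\mapsto\hat w$ and $w\mapsto\check w$ are additive, injective and $S$-equivariant. We have
\begin{equation}\label{eq:products}
a\hat w=\check w\in\jj,\qquad\hat wa=0.
\end{equation}
We use the same letters for the images of $a$ and $\hat w$ in $R$, where both products vanish.

Put $R_\sigma=R^{U_\sigma}$, so that $R_\tau\subseteq R_\sigma$ for $\sigma\subseteq\tau$. The purpose of inducing from a cocompact lattice is to obtain part (3) of the next lemma.

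\begin{lemma}\label{lem:generation}
\begin{enumerate}
\item Each ring $R_\sigma$ is finitely generated.
\item $R_\sigma$ is generated by the rings $R_c$, where $c\supseteq\sigma$ is a chamber.
\item Let $\rho$ be an edge and let $\tau,\tau',\tau''$ be distinct triangles of the same type containing $\rho$. Then $R_\tau$, $R_{\tau'}$ and $R_{\tau''}$ generate $R_\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
A compact open subgroup $U$ acts freely on $S/\Lambda_1$, with finitely many orbits. Hence evaluation at representatives of the orbits identifies $R^U$ with a finite power of $Q$. This proves (1).

Suppose that $U$ and $U'$ lie in a common compact subgroup. By freeness, $Us\Lambda_1\cap U's\Lambda_1=(U\cap U')s\Lambda_1$, so the ring generated by $R^U$ and $R^{U'}$ contains the indicator function of this set. An element of $R^{U\cap U'}$ supported on this set is the product of the indicator function with an element of $R^U$. Thus $R^U$ and $R^{U'}$ generate $R^{U\cap U'}$. This gives (2), and it reduces (3) to the equality $U_\tau\cap U_{\tau'}\cap U_{\tau''}=U_\rho$.

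The chambers containing $\rho$ are either the flags of the projective plane over $\FF_q$ or the points of $\mathbb P^1(\FF_q)\times\mathbb P^1(\FF_q)$. The group $K_\rho$ acts on them by projective transformations, with kernel $U_\rho$. In the first case, a transformation that fixes all lines through two distinct points is trivial, and so is one that fixes all points on two distinct lines. In the second case, an element of the intersection is trivial on one factor and fixes three points of the other, so it is trivial.
\end{proof}

\subsection{The groups}
We now fix the parameters. First choose $q$ so that
\begin{equation}\label{eq:q}
\frac{\sqrt q}{q+1}+\Big(\frac5{q+1}\Big)^{1/3}\le\varepsilon_4,
\end{equation}
and choose $\Lambda_1$. This determines the rings $R_\sigma$. Write $N_\sigma=\St_m(R_\sigma)$, and choose $m$ so large that the following hold.
\begin{enumerate}
\item[(a)] Every $N_\sigma$ has property $[\T_2]$.
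\item[(b)] For $\rho,\tau,\tau',\tau''$ as in Lemma \ref{lem:generation}(3), in every unitary representation of $N_\rho$ we have $\|P_{N_\tau}P_{N_{\tau'}}P_{N_{\tau''}}-P_{N_\rho}\|\le2/(q+1)$.
\end{enumerate}
This is possible by Theorem \ref{thm:rings}(1) and by two applications of Lemma \ref{lem:subrings}, since there are finitely many $S$-orbits of simplices and of such configurations.

Let $N$ be the direct limit of the groups $N_\sigma$, over all simplices of $X$, along the maps $N_\tau\to N_\sigma$ for $\sigma\subseteq\tau$. It is a countable perfect group on which $S$ acts with open stabilizers. We give $N$ the discrete topology and form the totally disconnected, locally compact group
$$\widehat G=S\ltimes N.$$

\begin{proposition}\label{prop:hatG}
The group $\widehat G$ has property $[\T_2]$.
\end{proposition}
\begin{proof}
Fix a chamber with vertex set $I=[4]$. For $J\subsetneq I$ let $\sigma_J$ be the face spanned by $I\setminus J$, and put $L_J=K_{\sigma_J}\ltimes N_{\sigma_J}$. The group $K_{\sigma_J}$ is transitive on the chambers containing $\sigma_J$, and for $J\ne\emptyset$ it is generated by the $K_{\sigma_j}$, $j\in J$. By Lemma \ref{lem:generation}(2) the group $L_J$ is then generated by the images of the $L_j$.

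Since $X$ is simply connected, $S$ is the direct limit of the $K_{\sigma_J}$. Compatible homomorphisms on the $L_J$ therefore define a homomorphism on $S$, and then, by conjugation, compatible homomorphisms on all the $N_\sigma$. So $\widehat G$ is the direct limit of the $L_J$. Each $L_J$ contains $N_{\sigma_J}$ as a cocompact lattice, and thus has $[\T_2]$ by (a). By Proposition \ref{prop:patch} it remains to prove that $V^{L_i}$ and $V^{L_j}$ are $\varepsilon_4$-orthogonal for every unitary representation $V$ of $L_{\{i,j\}}$.

Let $\rho=\sigma_{\{i,j\}}$. We may assume that $L_{\{i,j\}}$ has no non-zero invariant vectors. Let $v_i\in V^{L_i}$ and $v_j\in V^{L_j}$ be unit vectors. The link of $\rho$ is a regular bipartite graph, whose two sides $\Theta_i$ and $\Theta_j$ consist of the triangles containing $\rho$ of the two types. Define $f(g\sigma_i)=gv_i$ and $f(g\sigma_j)=gv_j$ for $g\in K_\rho$. Then $f(\tau)$ is fixed by $N_\tau$, and $\langle f(\tau),f(\tau')\rangle=\langle v_i,v_j\rangle$ for every edge $\tau\tau'$ of the link. The link is complete bipartite or is the incidence graph of a projective plane, so the second singular value of its normalized bipartite adjacency matrix is at most $\sqrt q/(q+1)$. Denoting by $\bar f_i$ and $\bar f_j$ the averages of $f$ over the two sides, we get
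$$|\langle v_i,v_j\rangle|\le\frac{\sqrt q}{q+1}+\|\bar f_i\|\,\|\bar f_j\|.$$

Let $T$ be the average of the projections $P_{N_\tau}-P_{N_\rho}$ over $\tau\in\Theta_i$. The vector $P_{N_\rho}\bar f_i$ is fixed by $L_{\{i,j\}}$, so it is zero. Hence $\bar f_i$ is the average of the vectors $(P_{N_\tau}-P_{N_\rho})f(\tau)$, and the Cauchy--Schwarz inequality gives $\|\bar f_i\|^2\le\|T\|$. Now $T^3$ is the average of $P_{N_\tau}P_{N_{\tau'}}P_{N_{\tau''}}-P_{N_\rho}$ over all triples in $\Theta_i$. The proportion of triples with a repetition is at most $3/(q+1)$, so (b) gives $\|T\|^3\le5/(q+1)$. The same bound holds for the other side, and \eqref{eq:q} yields $|\langle v_i,v_j\rangle|\le\varepsilon_4$.
\end{proof}

For a vertex $x$, the element $\hat w_x$ is fixed by $K_x$, so it lies in $R_\sigma$ for every simplex $\sigma\ni x$. Define
$$z_x=[x_{12}(a),x_{21}(\hat w_x)]\in N,$$
computed in any of these $N_\sigma$. We have $sz_xs^{-1}=z_{sx}$ for $s\in S$. If $y\sim x$, then $z_y$ can be computed in the group of the edge $xy$, and hence in $N_x$. By \eqref{eq:products} and Lemma \ref{lem:central}, applied in $N_x$,
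\begin{equation}\label{eq:relation}
z_x^{\lambda}=\prod_{y\sim x}z_y.
\end{equation}
Let $M\subseteq N$ be the normal closure of all the $z_x$. It is a discrete normal subgroup of $\widehat G$.

\begin{lemma}\label{lem:detect}
There is a homomorphism $\psi:M\to W$ with $\psi(z_x)=w_x$ which is $S$-equivariant and invariant under conjugation by $N$.
\end{lemma}
\begin{proof}
The subgroup $1+M_m(\jj)$ of $\GL_m(\widetilde R)$ is isomorphic to the additive group $M_m(\jj)$. At each point of $S$, conjugation by an element of $\GL_m(\widetilde R)$ acts on $M_m(\jj)$ as conjugation by an integer matrix, so it preserves the trace. Let $H$ be the quotient of $\GL_m(\widetilde R)$ by the normal subgroup $\{1+u:u\in M_m(\jj),\ \operatorname{tr}u=0\}$. The trace identifies the image of $1+M_m(\jj)$ with $\jj$, and this is a central subgroup of $H$.

For $r\in R$ the image of $e_{ij}(\tilde r)$ in $H$ does not depend on the lift $\tilde r\in\widetilde R$, and these elements satisfy the Steinberg relations. We obtain an $S$-equivariant homomorphism $N\to H$. By \eqref{eq:products},
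$$[e_{12}(a),e_{21}(\hat w)]=\operatorname{diag}(1+\check w,1,\dots,1),$$
so $z_x$ is mapped to the central element $\check w_x\in\jj$. Thus $M$ is mapped into the central subgroup $\{\check w:w\in W\}\cong W$.
\end{proof}

\subsection{Proof of the main theorem}
Define
$$G=S\ltimes(N/M),\qquad\Gamma_0=\Lambda_0\ltimes(N/M),\qquad\Gamma_1=\Lambda_1\ltimes(N/M).$$
Since $N/M$ is discrete and $G/\Gamma_i=S/\Lambda_i$, both $\Gamma_0$ and $\Gamma_1$ are lattices in $G$, and $\Gamma_1$ is cocompact.

\begin{restated}[Theorem \ref{thm:main} in the introduction]
The groups $G$ and $\Gamma_1$ have property $[\T_2]$. The group $\Gamma_0$ has non-zero cohomology in degree 2 with coefficients in $\CC$, and also with coefficients in a unitary representation without non-zero invariant vectors.
\end{restated}

\begin{proof}
1) Let $V$ be a unitary representation of $G$. As $G$ is a quotient of $\widehat G$, we have $H^1(G,V)=0$. Let $\widetilde G$ be the extension of $G$ by $V$ associated with a class in $H^2(G,V)$. By Proposition \ref{prop:hatG} the quotient map $\widehat G\to G$ lifts to a continuous homomorphism $\varphi:\widehat G\to\widetilde G$, and $\varphi$ restricts to a $\widehat G$-equivariant homomorphism $M\to V$.

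By \eqref{eq:relation} the function $f(x)=\varphi(z_x)$ solves \eqref{eq:hecke}. It is $S$-equivariant and $S$ has finitely many orbits of vertices, so $f$ is bounded. By Lemma \ref{lem:eigen}(1), $f=0$. Hence $\varphi$ is trivial on $M$ and descends to a splitting of the extension. Thus $G$ has $[\T_2]$, and so does its cocompact lattice $\Gamma_1$.

2) Let $f:X^{(0)}\to V$ be either of the solutions from Lemma \ref{lem:eigen}(2), viewed as a $\Lambda_0$-equivariant homomorphism $W\to V$. Let $\widehat\Gamma_0=\Lambda_0\ltimes N$ and $\Gamma_0=\widehat\Gamma_0/M$ act on $V$ through $\Lambda_0$. By Lemma \ref{lem:detect}, $f\circ\psi$ is a non-zero element of the middle term of the exact sequence
$$H^1(\widehat\Gamma_0,V)\longrightarrow\Hom(M,V)^{\Gamma_0}\longrightarrow H^2(\Gamma_0,V).$$
The group $N$ is perfect and acts trivially on $V$, so every 1-cocycle of $\widehat\Gamma_0$ vanishes on $N$, and in particular on $M$. The first map is therefore zero, and $H^2(\Gamma_0,V)\ne0$.
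\end{proof}

\section{Final remarks}

\subsection{Higher degrees}
Theorem \ref{thm:main} is proved only in degree 2. We do not know whether, for $n\ge3$, a group with $[\T_n]$ can contain a lattice without $(\T_n)$. Lemmas \ref{lem:exact}, \ref{lem:subrings} and \ref{lem:eigen} are not specific to degree 2. However, we have no control over the higher homology of the direct limit $N$, and Theorem \ref{thm:rings}(1) is limited to degree 2. Similarly, for $n\ge3$ Theorem \ref{thm:fp} concerns $(\T_n)$, as in Kazhdan's question, and not the stronger property $[\T_n]$.

\subsection{Stability}
If $R$ is a finitely presented ring and $m\ge4$, then $\St_m(R)$ is finitely presented \cite{KM}. A finitely presented group whose unitary cohomology vanishes in degree 2 is stable with respect to the Frobenius norm \cite{DGLT}. Theorem \ref{thm:rings} thus has the following consequence.

\begin{corollary}
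If $R$ is a finitely presented ring, then $\St_m(R)$ is Frobenius stable for all sufficiently large $m$.
\end{corollary}

\subsection{The range of vanishing}
In Theorem \ref{thm:rings}(1) the lower bound on $m$ depends only on the number of generators of $R$. In part (2) it also depends on $n$ and on the stable rank. We have not tried to optimize these bounds. It would be interesting to know whether $\SL_m(\ZZ[x])$ has property $(\T_{m-2})$, as $\SL_m(\ZZ)$ does.

\begin{thebibliography}{99}

\bibitem{AB} P.~Abramenko, K.~S.~Brown, \emph{Buildings}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem{BN} U.~Bader, P.~W.~Nowak, \emph{Cohomology of deformations}, J. Topol. Anal. 7 (2015), 81--104.

\bibitem{BS1} U.~Bader, R.~Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem{BS2} U.~Bader, R.~Sauer, \emph{Higher property T and below-rank phenomena of lattices}, arXiv:2511.20192.

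\bibitem{BH} A.~Borel, G.~Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. 298 (1978), 53--64.

\bibitem{BW} A.~Borel, N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{Bro} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem{DGLT} M.~De~Chiffre, L.~Glebsky, A.~Lubotzky, A.~Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma 8 (2020), e18.

\bibitem{DJ} J.~Dymara, T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002), 579--627.

\bibitem{EJ} M.~Ershov, A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem{Fur} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

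\bibitem{Gab} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973), 375--423.

\bibitem{vdK} W.~van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980), 269--295.

\bibitem{Kas} M.~Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. 170 (2007), 297--326.

\bibitem{Kaz} D.~Kazhdan, \emph{Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. 1 (1967), 63--65.

\bibitem{KM} S.~Krsti\'c, J.~McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999), 175--183.

\bibitem{LY} E.~Leuzinger, R.~Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. 193 (2021), 733--792.

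\bibitem{Mar} B.~Marchionna, \emph{Higher properties T and finiteness properties for twin building lattices}, arXiv:2611.10101.

\bibitem{Mil} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton Univ. Press, 1971.

\bibitem{Opp} I.~Oppenheim, \emph{Vanishing of cohomology with coefficients in representations in Banach spaces of groups acting on buildings}, Comment. Math. Helv. 92 (2017), 389--428.

\bibitem{RWW} O.~Randal-Williams, N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017), 534--626.

\bibitem{Sh1} Y.~Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES 90 (1999), 145--168.

\bibitem{Sh2} Y.~Shalom, \emph{The algebraization of Kazhdan's property (T)}, Proceedings of the ICM, Madrid 2006, Vol. II, 1283--1310.

\bibitem{Vas} L.~N.~Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR Sb. 8 (1969), 383--400.

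\end{thebibliography}

\end{document}
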